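# The probability that a random graph is triangle-free: an asymptotic formula through the phase transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the probability that $G(n,p)$ is triangle-free up to a factor $1+o(1)$, for all $p$ below the range in which the conditioned graph is known to be bipartite. For $p=\Theta(n^{-1/2})$ this probability was known only up to a factor $\exp(o(n^{3/2}))$. We deduce that the phase transition has a window of width $n^{-2}$ with a logistic profile, and that the ordered phase dominates at the critical point, as conjectured by Jenssen, Perkins, Potukuchi and Simkin. We also count triangle-free graphs with $\Theta(n^{3/2})$ edges asymptotically, outside the interval of densities skipped by the transition.

## 1. Introduction

Let $P_n(p)$ be the probability that $G(n,p)$ is triangle-free, and let $\mu$ be the law of $G(n,p)$ conditioned on this event. Throughout,
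$$\varepsilon=n^{-1/2},\qquad p=c\varepsilon,\qquad \lambda=p/(1-p),\qquad N=\tbinom n2 .$$

### Previous results

*The logarithm.* Janson, Łuczak and Ruciński [8] found the order of $\log P_n$. Its leading constant follows from their inequality when $c\to0$, and from Łuczak's work [16] when $c\to\infty$. Janson and Warnke [9] extended such results to lower tails, again excluding $c=\Theta(1)$. Jenssen, Perkins, Potukuchi and Simkin [11] treated $c<e^{-1/2}$.

In 2026, Kwan and Pham [14], and independently the authors of [13], proved a variational formula for every fixed $c$. Kwan and Pham solved it and found a single phase transition, at $c^*=4.3408\ldots$. Huang and Li [7] classified the optimizers of the related constrained problem.

*The probability itself.* Asymptotic formulas for $P_n$ were known in two ranges.

- For $p\le n^{-1/2-\delta}$ they are due to Stark and Wormald [21] and to Mousset, Noever, Panagiotou and Samotij [18], following Wormald [23].
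- For $p\ge(\sqrt3+\delta)\sqrt{\log n/n}$ the conditioned graph is bipartite with high probability, by Osthus, Prömel and Taraz [19], following [6, 20]. Jenssen, Perkins and Potukuchi [10] obtained formulas down to a smaller constant multiple of $\sqrt{\log n/n}$.

We close the gap between these ranges.

### New results

Let $w=w(c)$ solve $w=ce^{-w^2}$. For $c\ge4.3$, let $(a,b)$ be the unique solution (see Section 6) of
$$a=ce^{-(a^2+b^2)/2},\qquad b=ce^{-ab},\qquad ab\le0.02, \tag{1}$$
and put
$$\kappa=b-a-\frac{a(b^2-a^2)^2}{8(1+a^2)}.$$

**Theorem 1.** There are real-analytic functions $f_0,\dots,f_3$ on $[0,\infty)$ and $g_0,\dots,g_3$ on $[4.3,\infty)$ with the following property. Set
$$P_n^{\rm dis}(c)=\exp\big(f_0n^{3/2}+f_1n+f_2n^{1/2}+f_3\big),$$
$$P_n^{\rm ord}(c)=\frac{2^n}{\sqrt{2\kappa}\,n^{1/4}}\exp\big(g_0n^{3/2}+g_1n+g_2n^{1/2}+g_3\big).$$
Then, uniformly for $0<c\le\log n$,
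$$P_n(c/\sqrt n)=(1+o(1))\big(\mathbf 1_{c\le4.4}\,P_n^{\rm dis}(c)+\mathbf 1_{c\ge4.3}\,P_n^{\rm ord}(c)\big).$$
With $\chi(x)=\log(1+x)-x+x^2/2$ and $M=\frac12\begin{pmatrix}a^2&b^2\\ab&ab\end{pmatrix}$, the first coefficients are
$$f_0=\frac w2+\frac{w^3}3-\frac c2,\qquad f_1=-\frac{(c-w)^2}4+\frac{w^6}{24}-\frac{\chi(w^2)}2,$$
$$g_0=\frac{a+b}4+\frac{a^3+3ab^2}{12}-\frac c2,$$
$$g_1=-\frac{(c-a)^2+(c-b)^2}8+\frac{a^6+4a^3b^3+3a^2b^4}{192}-\frac{\operatorname{tr}\chi(M)}2 .$$

The other coefficients are determined by the recursions in Sections 5 and 6; we do not give closed forms for them. The range $c>\log n$ is covered by [19].

At $c=c^*$ we have $w\approx1.1518$, $a\approx0.00036$ and $b\approx4.3340$. Hence
$$\Lambda:=g_0'-f_0'=\frac{a+b-2w}{4c^*}\approx0.117,\qquad \Xi:=\log2+g_1-f_1\approx0.693-2.355+2.644=0.982 .$$
Call a graph *ordered* if some cut contains 99% of its edges.

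**Corollary 2.** There is a sequence
$$p_n^*=c^*n^{-1/2}-(\Xi/\Lambda)\,n^{-1}+O(n^{-3/2}),\qquad \Xi/\Lambda\approx 8.4,$$
such that, for fixed real $x$ and $p=p_n^*+x/n^2$,
$$\mu(G\text{ is ordered})\to\frac1{1+e^{-\Lambda x}} .$$
With the complementary limiting probability, the maximum cut contains a fraction $1/2+o(1)$ of the edges. At $p=c^*/\sqrt n$ the graph is ordered with high probability.

The last sentence proves the final assertion of [11, Conjecture 1] for triangle-freeness. The rate function cannot decide this assertion, because the two phases tie at order $n^{3/2}$.

Put $\beta(c)=w/2$ for $c<c^*$ and $\beta(c)=(a+b)/4$ for $c>c^*$.

**Corollary 3.** Let $m/n^{3/2}$ tend to a positive finite limit outside $[\beta(c^*-),\beta(c^*+)]\approx[0.576,1.084]$, and write the limit as $\beta(c_0)$. Let $F_n=P_n^{\rm dis}$ if $c_0<c^*$, and $F_n=P_n^{\rm ord}$ otherwise. Let $c=c_0+o(1)$ solve $Np+c(1-p)F_n'(c)/F_n(c)=m$. Then the number of triangle-free graphs on $[n]$ with $m$ edges is
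$$(1+o(1))\,\frac{F_n(c)\,p^{-m}(1-p)^{m-N}}{\sqrt{2\pi c_0\beta'(c_0)\,n^{3/2}}}.$$

### Method and credit

We use the variational formula only for qualitative information about the conditioned graph. We then show that an exact system of identities for codegrees improves this information to an expansion of any order.

In the disordered phase, the usual recursion for marginals stops contracting at $c=\sqrt{e/2}$, far below $c^*$. The main new step is to centre the system at its Poisson limit, using the Stein–Chen equation [5]. After two linear equations are solved, the centred system contracts.

Several other devices are borrowed.

- Conditioning on $G-v$ is taken from [11].
- Classes of graphs with bounded degrees inside a cut come from [1, 10].
- Section 6 uses a ratio recursion in the spirit of Weitz [22] and of Liebenau and Wormald [15].
- Lemma 12 uses the exponential mechanism of McSherry and Talwar [17].

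## 2. Conventions and quoted results

Write $A_G$ for the adjacency matrix and $|G|$ for the number of edges. Let $Y_{uv}$ be the number of common neighbours of $u$ and $v$, and let $O_{uv}=\mathbf 1[Y_{uv}=0]$. For a matrix $B$, put $\|B\|=\max_{S,S'}|\sum_{S\times S'}B|$.

A quantity is *negligible* if it is $O(\exp(-\log^Kn))$ for every $K$. An event holds *w.o.p.* if it fails with negligible probability. By Harris's inequality, a product measure conditioned on a decreasing event is stochastically dominated by the product measure. We call this *domination*.

A *kernel* is a bounded symmetric measurable function $U\ge0$ on $[0,1]^2$. Let $\hom(F,U)$ be the homomorphism density. Put $i_c(u)=u\log(u/c)-u+c$ and
$$\mathcal F_0(U)=-\tfrac12\iint i_c(U)-\tfrac16\hom(K_3,U).$$
A *maximizer* maximizes $\mathcal F_0$ over kernels $U\le c$. Let $B_{a,b}$ be the kernel with two equal blocks, with value $a$ inside the blocks and $b$ across. A graph is *$\delta$-close* to $U$ if, for some ordering of its vertices, the step function of $\sqrt nA_G$ is within $\delta$ of $U$ in cut norm.

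We quote four results. The proofs of (B) and (C) are computer-assisted.

**(A)** [14, Corollary 1.2] If $c\to c_0\in(0,\infty)$, then $n^{-3/2}\log P_n$ tends to the maximum of $\mathcal F_0$ at $c_0$.

**(B)** [7, Theorem 1.3] Let $0<r<1$. Every kernel $U\le1$ that minimizes $\iint i_1(U)$ subject to $\hom(K_3,U)\le r^3$ is, up to relabelling, some $B_{a',b'}$, possibly constant.

**(C)** [14, Theorem 1.6 and the discussion after it] Among the kernels $B_{a',b'}$, the maximizer is constant for $c<c^*$ and non-constant for $c>c^*$. The two kinds tie at $c^*$.

**(D)** ([10]; see [12, Theorem 4.2]) If $c\to\infty$, then with $\mu$-probability $1-o(1)$ there is a partition $(V_1,V_2)$ with $\big||V_1|-|V_2|\big|\le n/10$ and all degrees inside the parts at most $1/(96e^3\lambda)$.

**The maximizers.** A maximizer is positive almost everywhere and is not identically $c$. It minimizes $\iint i_c$ for its triangle density, so by (B) it is some $B_{a',b'}$. Stationarity gives the two equations in (1). In particular, a constant maximizer equals $w$.

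Suppose that $c\ge4.3$ and $a'\ne b'$. Comparison with the constant $(a'+b')/2$ gives
$$\frac{(b'-a')^3}{48}\ge\frac{(b'-a')^2}{8(a'+b')},\qquad\text{that is,}\qquad b'^2-a'^2\ge6.$$
Put $u=\log(b'/a')=(b'-a')^2/2$. Then $u\coth(u/2)\ge3$, so $u>2.5$. In this range $b'=\sqrt{2u}/(1-e^{-u})$ increases with $u$, and $a'b'=b'^2e^{-u}$ decreases. Endpoint bounds on $[2.5,3]$, $[3,4.5]$ and $[4.5,7]$ give $c=b'e^{a'b'}<4.3$ there. So $u>7$ and $a'b'<0.02$.

Thus the maximizers are $w$ for $c<c^*$, $B_{a,b}$ for $c>c^*$, and both at $c^*$.

## 3. Coarse structure

**Lemma 4.** Given $K\ge1$ and $\gamma>0$, there is $\delta>0$ such that the following holds for large $n$. Let $H$ be a graph on a set $V$ with $|V|\le n$. Let $W$ be a symmetric matrix with entries in $[0,K]$ and $\|A_H-\varepsilon W\|\le\delta n^{3/2}$. Let $\psi:V\to[0,K]$ and $1\le m\le K\sqrt n$.

(a) Let $\Sigma_m$ be the sum of $\prod_j\psi(x_j)\exp(\varepsilon\sum_{i<j}W_{x_ix_j})$ over sequences of $m$ distinct, pairwise non-adjacent vertices. Then $|\Sigma_m^{1/m}-\sum_s\psi(s)|\le\gamma n$.

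(b) Suppose also that $H$ has maximum degree at most $K\sqrt n$, and let $z\in[0,1]$. Then all but $(\gamma n)^m$ sequences in $V^m$ satisfy $|\sum_s\psi(s)(D_m(s)-1)|\le\gamma n$, where
$$D_j(s)=\prod_{i\le j}z^{A_H(x_i,s)}\,e^{(1-z)\varepsilon W_{x_is}}.$$

*Proof.* Constants $C$ depend only on $K$. Put $M_j=\sum_s\psi(s)D_j(s)$, and note that $D_j\le C$. If $x_{j+1}=x$, then
$$M_{j+1}-M_j=-(1-z)\sum_s\psi(s)D_j(s)\big(A_H(x,s)-\varepsilon W_{xs}\big)+O(1+\varepsilon\deg x).$$
The absolute values of this expression, summed over $x$, total at most $C\delta n^{3/2}$. So all but $C\sqrt\delta\,n$ choices of $x$ are *good*, meaning that $|M_{j+1}-M_j|\le\sqrt{\delta n}$. Any step increases $M_j$ by at most $C\sqrt n$. Under the degree assumption, any step changes it by at most $C\sqrt n$.

Fix a small $\alpha>0$. If $\delta$ is small enough, the number of sequences with more than $\alpha m$ bad steps is at most $(2n)^m(C\sqrt\delta)^{\alpha m}\le(\alpha n)^m$. Every other sequence has $M_j\le M_0+C\alpha n$ for all $j$. Under the degree assumption it has $|M_j-M_0|\le C\alpha n$. This proves (b).

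For (a), take $z=0$. The summand is $\prod_j\psi(x_j)D_{j-1}(x_j)$. Summing over $x_m,x_{m-1},\dots$ in turn gives
$$\Sigma_m\le(M_0+C\alpha n)^m+(C\alpha n)^m.$$
Using only good steps to new vertices gives $\Sigma_m\ge(M_0-C\alpha n)_+^m$. ∎

Let $I$ contain each $x$ independently with probability $\varepsilon\psi(x)$, and put $\mathcal E(I)=\varepsilon\sum_{\{x,y\}\subseteq I}W_{xy}$. Summing the upper bound in (a) with weights $\varepsilon^m/m!$ gives
$$\mathbb E\Big[\mathbf 1\big(I\text{ independent},\ |I|\le K\sqrt n\big)\,e^{\mathcal E(I)}\Big]\le e^{\gamma\sqrt n+K^2}.\tag{2}$$

The next statement is the structural companion of (A). We claim no novelty for it, but include a proof because we need the exponential error bound.

**Proposition 5.** Let $c\to c_0\in(0,\infty)$ and $\delta>0$. With $\mu$-probability $1-e^{-\Omega(n^{3/2})}$, the graph is $\delta$-close to a maximizer at $c_0$.

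*Proof.* Suppose not. Along a subsequence there are then families $\mathcal A$ of triangle-free graphs, none $\delta$-close to a maximizer, with $\mu(\mathcal A)=e^{-o(n^{3/2})}$. By domination and Chernoff's bound, we may assume that they satisfy $e(S,S')\le p|S||S'|+o(n^{3/2})$ for all $S,S'$.

Apply the sparse weak regularity lemma and the compactness of bounded kernels in the cut metric [2, 3, 4]. After passing to subfamilies and a subsequence, all graphs in $\mathcal A$ are $o(1)$-close to one kernel $U\le c_0$, which is not a maximizer. At the cost of a factor $n!$, they all use the same vertex ordering.

Fix a large $q$. Let $W$ be $1/q$ plus the average of $U$ over the $q\times q$ grid, and let $V_1,\dots,V_q$ be the corresponding blocks of vertices. Let $\mathbb P'$ be the product measure with edge probabilities $\varepsilon W$. Write $o_q(1)$ for terms that vanish when $n\to\infty$ and then $q\to\infty$. On $\mathcal A$,
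$$\log\frac{d\mathbb P}{d\mathbb P'}=n^{3/2}\Big(-\tfrac12\iint i_{c_0}(U)+o_q(1)\Big).$$

For $v\in V_k$, let $I_v$ be its neighbourhood in the earlier blocks. Put $\mathcal E_v=\mathcal E(I_v)\mathbf 1[|I_v|\le K\sqrt n]$, with $K=c_0+1$. On $\mathcal A$, the graph on the earlier blocks satisfies the hypothesis of Lemma 4 with $\delta=o_q(1)$, and $I_v$ is independent in it. Exposing the blocks in order and applying (2) to each vertex gives
$$\mathbb E'\big[\mathbf 1_{\mathcal A}\exp\textstyle\sum_v\mathcal E_v\big]\le\exp(o_q(1)n^{3/2}).$$
On $\mathcal A$, all but $o(n)$ vertices have the degrees into $V_1,\dots,V_q$ that $U$ predicts, up to $o(\sqrt n)$. Hence
$$\sum_v\mathcal E_v=n^{3/2}\big(\tfrac16\hom(K_3,U)+o_q(1)\big).$$
Therefore $\mathbb P(\mathcal A)\le\exp(n^{3/2}(\mathcal F_0(U)+o_q(1)))$, which contradicts (A). ∎

## 4. Exact identities and bootstrapping

Let $\nu$ be a product measure with edge probabilities $p_e=c_e\varepsilon\le p$, conditioned on a decreasing family $\mathcal R$ of triangle-free graphs. Put $\lambda_e=p_e/(1-p_e)$. In both applications we will check the following *interior condition*: w.o.p. under $\nu$, adding at most $\log^3n$ edges without creating a triangle keeps the graph in $\mathcal R$.

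Let $R$ be a set of $O(\log^2n)$ vertices, called *roots*. For a function $\Psi$ of $Y=(Y_e)_{e\in\binom R2}$, put
$$\langle\Psi\rangle_R=\mathbb E_\nu\big[\mathbf 1(G[R]\text{ is empty})\,\Psi(Y)\big].$$
For $S\subseteq R$ and $s\notin R$, let $1_S(e)=\mathbf 1[e\subseteq S]$ and $\lambda_{s,S}=\prod_{x\in S}\lambda_{sx}$. For bounded $\Psi$,
$$\langle\Psi\rangle_R=\sum_{S\subseteq R}\lambda_{s,S}\Big\langle\Psi(Y+1_S)\prod_{x\in S}O_{sx}\Big\rangle_{R+s},\tag{3}$$
$$\langle Y_e\Psi\rangle_R=\sum_{s\notin R}\ \sum_{e\subseteq S\subseteq R}\lambda_{s,S}\Big\langle\Psi(Y+1_S)\prod_{x\in S}O_{sx}\Big\rangle_{R+s},\tag{4}$$
up to a negligible error in each bracket on the right.

To prove these, sort graphs by the set $S$ of roots adjacent to $s$, and delete the edges from $s$ to $S$. This lowers $Y$ by $1_S$. Since $G[R]$ is empty, restoring the edges creates no triangle exactly when $O_{sx}=1$ for all $x\in S$. The interior condition accounts for the error.

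In the same way $\nu(e\in G)=\lambda_e\langle O_e\rangle_e$, with a negligible error in the bracket. We recover probabilities from these marginals through
$$d\log\mathbb P(\mathcal R)=\sum_e\frac{\nu(e\in G)-p_e}{1-p_e}\,d\log c_e.\tag{5}$$

Our unknowns will be indexed by objects $\tau$ built on a root set $R$, of size $|\tau|=|R|+1$. There is a second small parameter $t$, which is zero in Section 5. Put $h=\varepsilon+|t|$.

A function is *tame* if it is bounded by a polynomial in $c$ and $|\tau|$. It *has an expansion of order $k$* if, on each range $|\tau|\le K\log^2n$, it is the sum of

- a polynomial in $(\varepsilon,t)$ of degree less than $k$, with tame coefficients that do not depend on $n$ or $t$, and
- an error equal to $h^k$ times a tame function.

**Lemma 6.** Let $T$ be a linear operator, not depending on $n$ or $t$, with
$$|Tx(\tau)|\le0.6\sup_{|\tau'|\le|\tau|+3}|x(\tau')|.$$
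Suppose that $x=Tx+y$, where $x$ is tame on these ranges and $y$ has an expansion of order $k$. Then so does $x$. Its coefficients are obtained by applying $\sum_{j\ge0}T^j$ to those of $y$.

*Proof.* Write $x=\sum_{j<J}T^jy+T^Jx$ with $J=\lceil\log^2n\rceil$. The series $\sum_j0.6^j(|\tau|+3j)^C$ is tame. Its tail from $J$ onward, and the term $T^Jx$, are smaller than every power of $\varepsilon$. ∎

## 5. The disordered phase

Let $\mathcal D$ be the family of triangle-free graphs with at most $0.8n^{3/2}$ edges. Put $\nu=\mu(\cdot\mid\mathcal D)$ and $\theta=w^2$.

**Proposition 7.** There are real-analytic functions $f_j$ such that, for each $k$ and uniformly for $0<c\le c^*+o(1)$,
$$\log\mathbb P(\mathcal D)=\sum_{j<k}f_j(c)\,n^{(3-j)/2}+O(n^{(3-k)/2}).$$

For the qualitative estimates we may pass to a subsequence with $c\to c_0\in[0,c^*]$. We first claim that for every $\delta>0$,
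$$\text{w.o.p. under $\nu$, the graph is $\delta$-close to the constant $w$.}\tag{6}$$

For $c_0=0$ this follows from domination, and for $0<c_0<c^*$ from Proposition 5. For $c_0=c^*$, changing $c$ to a nearby $c'<c^*$ changes $\log\mathbb P(\mathcal D)$ by $O(|c-c'|n^{3/2})$. So $\mu(\mathcal D)=e^{-o(n^{3/2})}$, by (A) and continuity. Proposition 5 therefore applies under $\nu$, and the bound on the number of edges excludes $B_{a,b}$.

Since $w/2<0.6$, statement (6) also gives the interior condition.

**Lemma 8.** Fix $r$ and $\gamma>0$. W.o.p., for all distinct $u_1,\dots,u_r$, the empirical law of $(Y_{u_1s},\dots,Y_{u_rs})$ over the vertices $s$ is within $\gamma$ of $\mathrm{Po}(\theta)^{\otimes r}$ in total variation.

*Proof.* If $c_0=0$, then w.o.p. all degrees are at most any given multiple of $\sqrt n$, and the claim is immediate. So let $c_0>0$.

Condition on $H=G-u_1$. By (6) and domination, we may assume that $H$ satisfies all hypotheses of Lemma 4 with $W\equiv w$, and has fewer than $0.7n^{3/2}$ edges. The neighbourhood $I$ of $u_1$ is then an independent set of $H$, chosen with weight $\lambda^{|I|}$. By domination, w.o.p. $|I|\le K\sqrt n$.

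Let $\gamma'>0$ be arbitrarily small. By Lemma 4(a), the sets of size $\phi\sqrt n$ have total weight
$$\exp\big(\sqrt n\,[\phi\log(ec/\phi)-w\phi^2/2+O(\gamma')]\big).$$
The main term is strictly concave in $\phi$, with a positive maximum at $\phi=w$. So w.o.p. $\varepsilon|I|$ is arbitrarily close to $w$. The exceptional sets in Lemma 4(b) have total weight at most $e^{\lambda\gamma'n}$, so they have negligible probability.

Apply Lemma 4(b) with $z=z_1$ and $\psi(s)=\prod_{i\ge2}z_i^{Y_{u_is}(H)}$. These codegrees differ between $H$ and $G$ only for $s\in I$. By induction on $r$, the empirical generating function at any fixed point of $[0,1]^r$ is w.o.p. arbitrarily close to $\prod_ie^{-(1-z_i)\theta}$. By the continuity theorem for generating functions, finitely many points suffice. A union bound over the $u_i$ completes the proof. ∎

A *diagram* $\tau$ consists of a root set $R$, a graph $F$ on $R$, and for each $e\in F$ a function $\varphi_e:\mathbb N\to[-1,1]$ with mean zero under $\mathrm{Po}(\theta)$. Put
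$$m(\tau)=\Big\langle\prod_{e\in F}\varphi_e(Y_e)\Big\rangle_R .$$
By symmetry, this does not depend on where the roots lie in $[n]$.

**Lemma 9.** Fix $r$ and $\gamma>0$, and let $n$ be large. If $|R|\le\log^3n$ and $F$ has an independent set $J$ of vertices with degrees in $[1,r]$, then $|m(\tau)|\le2\gamma^{|J|}$.

*Proof.* Fix a graph with maximum degree $O(\sqrt n)$ that satisfies Lemma 8 with error $\gamma/5$, for all tuples of length at most $r$. The other graphs contribute a negligible amount, which is $o(\gamma^{|J|})$. Average over the positions of the roots, first fixing those outside $J$.

For $i\in J$, let $\psi_i(s)$ be the product of the factors on the edges at $i$ when $i$ is placed at $s$. Set $\psi_i(s)=0$ if $s$ equals or is adjacent to a fixed root. Then $|\psi_i|\le1$, and the mean of $\psi_i$ has absolute value at most $\gamma/2$.

Let $(s_i)_{i\in J}$ be independent uniform vertices. Say that two of them *clash* if they are equal or adjacent. Let $\iota(J')$ indicate that there is no clash within $J'$. Up to a factor $1+o(1)$, the required average is $\mathbb E[\iota(J)\prod_i\psi_i(s_i)]$. Write
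$$\iota(J)=\sum_{J'\subseteq J}\hat\iota(J'),\qquad \hat\iota(J')=\sum_{J''\subseteq J'}(-1)^{|J'\setminus J''|}\iota(J'').$$
We have $|\hat\iota(J')|\le2^{|J'|}$, and $\hat\iota(J')=0$ unless every member of $J'$ clashes with another member.

In that case some subset of at most $|J'|/2$ members has a clash with each remaining member. So this case has probability at most $2^{|J'|}(C|J|\varepsilon)^{|J'|/2}$. The variables outside $J'$ average independently. Summing over $J'$ gives the bound $\big(\gamma/2+4\sqrt{C|J|\varepsilon}\big)^{|J|}\le\gamma^{|J|}$. ∎

*Proof of Proposition 7.* Fix $d\ge2$, and consider diagrams whose graph $F$ is $d$-degenerate.

**Step 1: corrections.** A *correction* is a negligible error plus a series $\sum_{j\ge1}\varepsilon^jL_jm(\tau)$. Here each $L_jm(\tau)$ is a finite linear combination of values $m(\tau')$, and for some $C=C(d)$:

- its coefficients do not depend on $n$, and their absolute values sum to at most $(C|\tau|)^{Cj}$;
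- $|\tau'|\le|\tau|+3$, and the graph $F'$ of $\tau'$ differs from $F$ in at most $Cj$ edges.

The terms with $S\ne\emptyset$ in (3), and those with $S\neq e$ in (4), are corrections. Indeed, they have order $\varepsilon^{|S|}$ and $\varepsilon^{|S|-2}$ respectively. They shift at most $d|S|$ factors and introduce $|S|$ new ones. Each of these factors is a constant plus a bounded multiple of a centred function. Replacing $(n-|R|)\lambda^2$ by $c^2$ also costs a correction.

Write $\simeq$ for equality up to a correction. By (3), adding an isolated root changes $m$ by a correction. In particular, $m(\tau)\simeq1$ when $F$ has no edges.

**Step 2: the centred equation.** Otherwise choose an edge $e=uv$ of $F$ by a fixed rule. Let $\Psi$ be the product of the other factors, and let $F_0=F-e$. Define $\hat\varphi(0)=0$ and
$$\hat\varphi(y+1)=\sum_{i\ge0}\varphi_e(y+1+i)\frac{y!\,\theta^i}{(y+1+i)!}.\tag{7}$$
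Then $|\hat\varphi|\le e^\theta$, and $\hat\varphi$ solves the Stein–Chen equation $\varphi_e(y)=y\hat\varphi(y)-\theta\hat\varphi(y+1)$. By (3) and (4),
$$m(\tau)\simeq\big\langle\Psi\,\hat\varphi(Y_e+1)\,(c^2O_{su}O_{sv}-\theta)\big\rangle_{R+s}.$$
Let $\xi(y)=\mathbf 1[y=0]-e^{-\theta}$, and write $\xi_{su}=\xi(Y_{su})$. Since $ce^{-\theta}=w$,
$$c^2O_{su}O_{sv}-\theta=cw(\xi_{su}+\xi_{sv})+c^2\xi_{su}\xi_{sv}.$$
Split $\hat\varphi(\cdot+1)$ into its Poisson mean $\alpha$ and a centred function. We obtain
$$m(\tau)\simeq\alpha cw\,(m_u+m_v)+\text{higher terms}.\tag{8}$$
Here $m_u$ is the value of the diagram $F_0+us$, with $\xi$ on the new edge. *Higher terms* means a bounded linear combination of boundedly many diagrams with more edges than $F$.

Let $m_*$ be the value of $F_0$ together with a new isolated edge carrying $\xi$. For $\varphi_e=\xi$, formula (7) gives $\alpha=-e^{-\theta}$, so $\alpha cw=-\theta$. Apply (8) to the new edge in $m_u$ and in $m_*$, and discard the extra isolated roots. This gives
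$$m_u\simeq-\theta(m_u+m_*)+\text{higher terms},\qquad m_*\simeq-2\theta m_*+\text{higher terms}.$$
Since $1+2\theta$ and $1+\theta$ are nonzero, we can solve for $m_*$, $m_u$ and $m_v$. Substituting in (8), we get
$$m(\tau)\simeq\mathbf 1[F\text{ has no edges}]+Tm(\tau).\tag{9}$$
Here $Tm(\tau)$ involves only diagrams with more edges than $F$ and at most three more roots. They are $d$-degenerate, because each new root has at most two earlier neighbours. The coefficients have total absolute value at most a constant $C_0\geq1$, which does not depend on $d$.

**Step 3: contraction.** Put $\delta=1/(2C_0)$ and $x(\tau)=\delta^{-|F|}m(\tau)$. In these variables $T$ satisfies the hypothesis of Lemma 6.

A $d$-degenerate graph $F$ has at least $|F|/d$ non-isolated vertices, and at least half of them have degree at most $4d$. It is $(d+1)$-colourable. So it has an independent set of at least $|F|/(2d(d+1))$ vertices with degrees in $[1,4d]$.

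Lemma 9, with $\gamma=\delta^{2d(d+1)}$, now gives $|x(\tau)|\le2$. For each $\tau'$ occurring in $L_j$, it also gives $|m(\tau')|\le2\delta^{|F|}\gamma^{-2Cj}$. So the terms with $j>k$ in a correction contribute $\varepsilon^{k+1}$ times a tame function to the equation for $x$.

We induct on $k$, for all $d$ at once. Suppose that $x$ has an expansion of order $k$ on every degeneracy class. The terms with $1\le j\le k$ involve diagrams of bounded degeneracy and carry a factor $\varepsilon$. So the rescaled correction in (9) has an expansion of order $k+1$. By Lemma 6, so does $x$.

**Step 4: integration.** We now have expansions of all orders for $\nu(e\in G)/p=\langle e^{-\theta}+\xi(Y_e)\rangle_e/(1-p)$. Integrating (5) from $0$ to $c$ gives the stated expansion.

It remains to prove analyticity. By induction on $j$, the coefficient of $\varepsilon^j$ in $m(\tau)$ vanishes once $|F|$ is large in terms of $j$ and $d$. This is because $T$ adds edges, while each $L_i$ removes boundedly many. So the series in Lemma 6 terminate.

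Each $f_j'$ is therefore a polynomial in $c$, $w$, $e^{-\theta}$, $(1+\theta)^{-1}$, $(1+2\theta)^{-1}$ and finitely many Poisson means. These are means of functions obtained from $\xi$ by shifting, centring and (7). All these operations on bounded sequences are analytic in $\theta$. ∎

## 6. The ordered phase

Let $4.3\le c\le\log n$. Fix a partition $\sigma=(V_1,V_2)$ with part sizes $(1\pm t)n/2$, where $|t|\le0.1$. Pairs of vertices are *internal* or *crossing*. Let $\mathcal B_\sigma$ be the family of triangle-free graphs whose internal degrees are at most $\Delta=0.02/p$.

**Proposition 10.** There are real-analytic functions $h_{ij}(c)=O(e^{-0.4c^2})$ such that, for each $k$,
$$\log\mathbb P(\mathcal B_\sigma)=\Big(\frac{n^2(1+t^2)}4-\frac n2\Big)\log(1-p)+n^{3/2}\Big(\sum_{i+j<k}h_{ij}\,\varepsilon^it^j+O(e^{-0.4c^2}h^k)\Big).$$

*Proof.* For $0<\rho\le1$, put $c_e=\rho c$ on internal pairs and $c_e=c$ on crossing pairs. Let $\nu$ be the resulting measure conditioned on $\mathcal B_\sigma$. All estimates are uniform in $\rho$. Put $\eta=c^2e^{-0.41c^2}$. For $c\geq4.3$,
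$$\eta<0.0095,\qquad (3c^2+1)\eta<0.54.$$

**The interior condition.** Condition on the internal graph, and let $uv$ be an internal non-edge. Go through the vertices $s$ of the other part in turn. Given that no earlier one is a common neighbour of $u$ and $v$, the conditioning on the crossing edges is still decreasing. At most $4\Delta$ crossing pairs can prevent the addition of $us$ and $vs$. By domination, $s$ is a common neighbour with conditional probability at least $p^2(1-4\Delta p)=0.92p^2$.

So $Y_{uv}=0$ has conditional probability at most $e^{-0.41c^2}$. Given the other internal edges, $uv$ is therefore present with probability at most $\lambda e^{-0.41c^2}$. Internal degrees are thus dominated by binomials with mean less than $\Delta/3$. W.o.p. they are all at most $\Delta/2$.

**The recursion.** For $z\in[0,1]^{\binom R2}$, put
$$Z(R,z)=\Big\langle\prod_ez_e^{Y_e}\Big\rangle_R,\qquad x_e(R,z)=\partial_{z_e}\log Z(R,z).$$
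The index $\tau$ records $R$, the side of each root, $z$ and $e$. By domination and Harris's inequality, $Z(R,z)\ge\exp(-O(c^2|R|^2))$. So the errors in (3) and (4) are also negligible as relative errors.

Extend $z$ to $R+s$ by $z_{sx}=1$. Lowering $z_{sx}$ to $0$ for each $x\in S$ in turn multiplies $Z$ by $e^{-I_{s,S}}$, where
$$I_{s,S}=\sum_{x\in S}\int_0^1x_{sx}\,dz_{sx}$$
is integrated along that path. Put $z^S=\prod_{e\subseteq S}z_e$. Dividing (4) by (3) gives, up to a negligible error,
$$x_e(R,z)=\sum_{s\notin R}\frac{\sum_{S\supseteq e}\lambda_{s,S}\,(\partial_{z_e}z^S)\,e^{-I_{s,S}}}{\sum_S\lambda_{s,S}\,z^S\,e^{-I_{s,S}}}.\tag{10}$$

Deleting both edges to a common neighbour shows that $0\le x_e\le n\lambda^2$. If $e$ is crossing, one of these two edges is internal. Deleting only the other one gives $x_e\le2\Delta\lambda=0.04+o(1)$. If $e$ is internal, keep only the terms of (10) with $S=e$ and $s$ in the other part. This gives $x_e\ge(0.45e^{-0.08}-o(1))c^2$. So $x$ lies in the convex set
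$$\Omega=\{x:\ x_e\ge0\text{ for crossing }e,\quad x_e\ge0.41c^2\text{ for internal }e\}.$$

**Contraction.** Write $\int ds$ for the average over the two sides of a new root $s$. Equation (10) says that $x=\Phi x+h\cdot(\text{tame})$, where
$$(\Phi x)_{uv}=\int c_{su}c_{sv}\,e^{-I_{s,\{u,v\}}}\,ds.$$
Suppose that two elements of $\Omega$ differ by at most $\delta_{\rm in}$ on internal pairs and $\delta_{\rm cr}$ on crossing pairs. Their images then differ by at most $\eta\delta_{\rm in}+c^2\delta_{\rm cr}$ and $\eta(\delta_{\rm in}+\delta_{\rm cr})$ respectively. So $\Phi$ contracts the norm $\max(\delta_{\rm in}/3c^2,\delta_{\rm cr})$ by a factor $0.54$.

Consider the elements of $\Omega$ that depend only on the type of $e$ and are at most $0.01$ on crossing pairs. The map $\Phi$ preserves this set, so it has a fixed point $(\theta_e)$ there. Put $W_e=c_ee^{-\theta_e}$. At $\rho=1$, the two values of $W$ solve (1). Any solution of (1) gives a fixed point in $\Omega$, so the solution is unique. Moreover,
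$$b\ge0.99c,\qquad a\le ce^{-0.49c^2},\qquad ac^3\le0.04,\qquad \kappa\ge0.98c.\tag{11}$$

Iterating the contraction $\lceil\log^2n\rceil$ times gives $x=\theta+h\cdot(\text{tame})$. Let $T$ be the derivative of $\Phi$ at $\theta$, and write
$$x-\theta=T(x-\theta)+y.$$
In the Taylor expansion of (10), every term of $y$ either is at least quadratic in $x-\theta$ or carries a factor $\varepsilon$ or $t$. The remainders are controlled because each derivative of $e^{-u}$ and of $1/(1+u)$ is bounded on $u\ge0$. So if $x$ has an expansion of order $k\ge1$, then $y$ has one of order $k+1$. By Lemma 6, $x$ has expansions of all orders.

The coefficients are analytic in $c$. Indeed, for complex $c$ near a given real value, $\theta$ is analytic and $T$ still has norm at most $0.6$. So the series in Lemma 6 converge locally uniformly.

**Integration.** Up to a negligible relative error,
$$\nu(e\in G)=\frac{\omega_e}{1+\omega_e},\qquad\omega_e=\lambda_e\exp\Big(-\int_0^1x_e(e,z)\,dz\Big).\tag{12}$$
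For internal $e$, both the integral and $\theta_e$ are at least $0.41c^2$. So the coefficients and remainders in the expansion of $\nu(e\in G)/p_e$ carry a factor $e^{-0.41c^2}c^{O(1)}$.

Now integrate (5) from $\rho=0$, where $\mathbb P(\mathcal B_\sigma)=1$, to $\rho=1$. The terms $-p_e$ give the multiple of $\log(1-p)$. The terms $\nu(e\in G)$ give the rest. ∎

## 7. The leading coefficients

For $c\le1/2$, the argument of Section 6 also applies to $\mathcal D$, with a single block. There $\Phi$ is a contraction on $\{x\ge0\}$, with constant $2c^2$. We can therefore compute in both phases at once. The formulas for $f_0$ and $f_1$ then extend to all $c$ by analyticity.

**Order $n^{3/2}$.** Set $\varepsilon=0$ in (10), and give the blocks masses $(1\pm t)/2$. The solution satisfies
$$W_{uv}=c_{uv}\exp\Big(-\int W_{su}W_{sv}\,ds\Big).\tag{13}$$
These are the stationarity equations of $\mathcal F_0$. Hence $d\mathcal F_0=\frac12\iint(W-c)\,d\log c$, which is the leading term of (5). So the coefficient of $n^{3/2}$, as a series in $t$, is the stationary value of $\mathcal F_0$. This gives $f_0$ and $g_0$.

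By symmetry, to first order in $t$ the internal values of $W$ are $a\pm\zeta$ and the crossing value is $b$. The quadratic part of $\mathcal F_0$ in $(t,\zeta)$ is
$$\tfrac14(a-b)t^2+\tfrac18(b^2-a^2)t\zeta-\tfrac18(a+a^{-1})\zeta^2 .$$
Its stationary value in $\zeta$ is $-\kappa t^2/4$.

Since $\mathbb P(\mathcal B_\sigma)$ is even in $t$, we may drop the odd terms in Proposition 10. Taking $k=4$ gives
$$\log\mathbb P(\mathcal B_\sigma)=\sum_{j\le3}g_j\,n^{(3-j)/2}-n^{3/2}t^2\Big(\frac\kappa4+O(c^2\varepsilon+e^{-0.4c^2}t^2)\Big)+o(1).\tag{14}$$
Here $g_j-h_{j0}$ equals $-\frac c4$, $-\frac{c^2}8$, $\frac c2-\frac{c^3}{12}$ and $\frac{c^2}4-\frac{c^4}{16}$ for $j=0,1,2,3$.

**Order $n$.** Take $t=0$ and put $y_e=1-z_e$. The coefficient of $\varepsilon$ in $x$ is the unique polynomially bounded solution of a linear equation, so it suffices to exhibit one. We seek it in the form $-\partial L/\partial y_e$. By (10), the equation is
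$$-\frac{\partial L}{\partial y_{uv}}=\int W_{su}W_{sv}\Big[(c-W)_{su}+(c-W)_{sv}+\nabla_sL+\sum_{x\in R\setminus\{u,v\}}W_{sx}(y_{ux}y_{vx}-y_{ux}-y_{vx})\Big]ds.$$
Here $\nabla_sL$ is the change in $L$ when $y_{su}$ and $y_{sv}$ go from $0$ to $1$. Take
$$L=\sum_e\big(\tfrac12D_ey_e^2-\vartheta_ey_e\big)+\tfrac12\sum_u\sum_{v,x\ne u}Q_u(v,x)y_{uv}y_{ux}-\sum_{\{u,v,x\}}\Theta_{uvx}\,y_{uv}y_{ux}y_{vx},$$
with coefficients that depend only on the blocks of the roots.

Define $(M_u\psi)(v)=\int W_{vs}W_{su}\psi(s)\,ds$. With one block, $M_u=w^2$. With two blocks, $M_u$ has the form of the matrix $M$ in Theorem 1 and has spectral radius below $0.11$. Matching the coefficients of $y_{ux}y_{vx}$, $y_{ux}$ and $y_{uv}$ gives, in turn,
$$\Theta_{uvx}=\int W_{su}W_{sv}W_{sx}\,ds,\qquad Q_u=(1+M_u)^{-1}M_uW,$$
$$D_{uv}=\int W_{su}W_{sv}(\Theta_{uvs}-W_{su}-W_{sv})\,ds.$$
The kernel $Q_u$ is symmetric, as required.

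Put $E_{uv}=c_{uv}-W_{uv}+\frac12\big(D_{uv}+Q_u(v,v)+Q_v(u,u)\big)$ and $\ell=E-\vartheta$. By (12),
$$\nu(e\in G)=\varepsilon W_e\big(1+\varepsilon\ell_e+O(\varepsilon^2)\big).$$
Matching the constant terms gives $(1+\mathcal K)\ell=J$, where
$$(\mathcal K\ell)_{uv}=\int W_{su}W_{sv}(\ell_{su}+\ell_{sv})\,ds,\qquad J_{uv}=E_{uv}-\int W_{su}W_{sv}Q_s(u,v)\,ds.$$
This equation is solvable, because $-\mathcal K$ is a restriction of the contraction $T$.

The operator $\mathcal K$ is self-adjoint for the weight $W$. Differentiating (13) gives $(1+\mathcal K)\,d\log W=d\log c$. So the coefficient of $n$ in (5) is
$$\tfrac12\iint\big(W\ell+c(W-c)\big)\,d\log c=\tfrac12\iint J\,dW+\tfrac12\iint(W-c)\,dc.$$
This is the differential of
$$\mathcal F_1=-\tfrac14\iint(c-W)^2+\tfrac1{24}\hom(K_4,W)-\tfrac12\int\operatorname{tr}\chi(M_u)\,du .$$
To check this, write $M_u=W\operatorname{diag}(W_{u\cdot})$, and use
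$$\chi'(M_u)=Q_u\operatorname{diag}(W_{u\cdot}),\qquad \chi'(M_u)W=M_uW-Q_u.$$
Finally, $\mathcal F_1$ vanishes at the starting points $c=0$ and $\rho=0$. Evaluating it at $w$ and at $B_{a,b}$ gives the stated $f_1$ and $g_1$.

As a check, $f_0=-c^3/6+c^5/4+\cdots$ and $f_1=-3c^6/8+\cdots$. These agree with the subcritical expansion in [21].

## 8. Proofs of the main results

By passing to subsequences, we may assume that $c\to c_0\in[0,\infty]$. For $c\ge4.3$, let $\mathcal B$ be the union of the families $\mathcal B_\sigma$ with $|t|\le t_0$. If $c_0=\infty$, take $t_0=0.1$. Otherwise take $t_0$ to be a small positive constant. In both cases the $O(\cdot)$ term in (14) is at most $\kappa/8$ for large $n$.

**Lemma 11.** We have $\mathbb P(\mathcal B)=(1+o(1))P_n^{\rm ord}(c)$. Conditioned on $\mathcal B$, the graph is with high probability ordered and outside $\mathcal D$.

*Proof.* Write $|V_1|=n/2+k$, so that $n^{3/2}t^2\kappa/4=\kappa\varepsilon k^2$. By (14), the sum of $\mathbb P(\mathcal B_\sigma)$ over unordered partitions is concentrated on $|k|\le n^{1/3}$. It is asymptotic to
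$$\frac12\cdot2^n\sqrt{\frac2{\pi n}}\cdot\sqrt{\frac\pi{\kappa\varepsilon}}\;\exp\Big(\sum_{j\le3}g_j\,n^{(3-j)/2}\Big)=P_n^{\rm ord}(c).$$

It remains to control overcounting. Condition on $\mathcal B_\sigma$ with $t=o(1)$. Expose the internal graph, and then the crossing pairs at a vertex $v$ one at a time. Until $np/2$ neighbours have been found, at most $\Delta np/2=0.01n$ candidates are adjacent to an earlier neighbour. Each other candidate is joined to $v$ with conditional probability at least $p(1-2\Delta p)=0.96p$. So w.o.p. all crossing degrees are at least $0.45np$. The graph is then ordered and outside $\mathcal D$.

Couple the crossing edges inside a $p$-random bipartite graph on $(V_1,V_2)$. By Chernoff's bound, with high probability that graph has maximum degree at most $0.51np$, and at least $0.2np|S|$ of its edges leave each set $S$ with $|S|\le n/2$. Hence
$$e_G(S,S^c)\ge0.14np|S|>2\Delta|S|\qquad\text{for }1\le|S|\le n/2.$$
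Suppose that $G$ also lies in $\mathcal B_{\sigma'}$, where $\sigma'$ is obtained by switching the sides of such a set $S$. Every edge leaving $S$ is internal for $\sigma$ or for $\sigma'$. So $e_G(S,S^c)\le2\Delta|S|$, a contradiction. ∎

**Lemma 12.** Let $c_0\in[c^*,\infty)$ and $\delta_n\to0$. The $\mu$-probability that $G$ is $\delta_n$-close to $B_{a,b}$ but lies outside $\mathcal B$ tends to zero.

*Proof.* For an equipartition $\sigma$, let $W_\sigma$ equal $a$ inside the parts and $b$ across them. Put $d(G,\sigma)=\|A_G-\varepsilon W_\sigma\|$. Let $G^v$ be $G$ with the edges at $v$ deleted.

**One vertex.** Fix $G^v$ and $\sigma$ with $d(G^v,\sigma)=o(n^{3/2})$. Let $U_v$ be the set of vertices that have more than $0.01/p$ neighbours on their own side in $G^v$. By (11), $|U_v|=o(n)$. We claim that, with conditional probability $1-e^{-\Omega(\sqrt n)}$, the neighbourhood $I$ of $v$ satisfies
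$$|I\cap U_v|\le0.001/p,\qquad\min_i|I\cap V_i|\le0.018/p.\tag{15}$$

The set $I$ is a $p$-random set conditioned to be independent. The first bound follows from domination, as does $|I|\le2c\sqrt n$.

By Harris's inequality, a $p$-random set misses $V_1$ and is independent with probability at least $\exp(-\sqrt n(c/2+ac^2/8+o(1)))$. By (11), $ac^2/8\le0.005/c$.

On the other hand, apply (2) with $\psi=\phi_i$ on $V_i$, and change measure. A $p$-random set is independent with $|I\cap V_i|=\phi_i\sqrt n/2$ with probability at most $\exp(-\sqrt n(\Gamma-o(1)))$, where
$$\Gamma=\tfrac12i_c(\phi_1)+\tfrac12i_c(\phi_2)+\tfrac14b\phi_1\phi_2.$$
So it suffices to show that $\Gamma\ge c/2+0.007/c$ whenever $0.036/c\le\phi_1\le\phi_2$.

If $\phi_1\ge1.5$, the last term alone exceeds $0.55c$. Otherwise put $u=c\phi_1/2\ge0.018$ and $r=c/\phi_1=c^2/(2u)\geq2.86$. Minimizing over $\phi_2$ gives
$$2\Gamma-c\ge\phi_1\big[r(1-e^{-0.99u})-1-\log r\big].$$
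For $u\ge2$, the bracket is at least $0.86r-1-\log r\ge0.4$. For $u\in[u_1,u_2]$, it is at least
$$\frac{c^2}2\cdot\frac{1-e^{-0.99u_2}}{u_2}-1-\log\frac{c^2}{2u_1}.$$
On each of $[0.018,0.1]$, $[0.1,0.8]$ and $[0.8,2]$, this expression increases with $c\geq 4.3$ and exceeds $0.5$ at $c=4.3$. So $\Gamma-c/2\ge0.2\phi_1\ge0.0072/c$, which proves (15).

**A common partition.** Given $G$, choose an equipartition $\sigma$ with probability $\pi(\sigma\mid G)$ proportional to $\exp(-n^{-1/4}d(G,\sigma))$. With high probability, $d(G,\sigma)$ is within $n^{5/4}$ of its minimum. If $\deg v\le2c\sqrt n$, then
$$\pi(\sigma\mid G)\le e^{O(n^{1/4})}\,\pi(\sigma\mid G^v).$$
This factor does not affect the failure probability $e^{-\Omega(\sqrt n)}$. So, outside an event of probability $o(1)$, a graph that is $\delta_n$-close to $B_{a,b}$ satisfies (15) for every $v$ with the same $\sigma$.

Now move to the other side every vertex with more than $0.018/p$ neighbours on its own side. For each $v$, the moved vertices other than $v$ lie in $U_v$. The new partition therefore has $t=o(1)$, and its internal degrees are at most $0.019/p$. So $G\in\mathcal B$. ∎

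**Proof of Theorem 1.** There are three cases.

- If $c_0<c^*$, then $\mu(\mathcal D)\to1$ by Proposition 5, or by domination when $c_0=0$. Apply Proposition 7. The ordered term, if present, is of smaller order, because $g_0<f_0$.
- If $c_0>c^*$, then $\mu(\mathcal B)\to1$ by Proposition 5 and Lemma 12, or by (D) when $c_0=\infty$. Apply Lemma 11. The disordered term, if present, is of smaller order, because $f_0<g_0$.
- If $c_0=c^*$, then $\mu(\mathcal D\cup\mathcal B)\to1$ by Proposition 5 and Lemma 12. By Lemma 11, $\mathbb P(\mathcal D\cap\mathcal B)=o(\mathbb P(\mathcal B))$. Add the two formulas. ∎

**Proof of Corollary 2.** Near $c^*$,
$$\log\frac{P_n^{\rm ord}}{P_n^{\rm dis}}=(g_0-f_0)n^{3/2}+(\log2+g_1-f_1)n+O(\sqrt n).$$
For $c=c^*+o(1)$, the derivative of the left side in $c$ is $(\Lambda+o(1))n^{3/2}$. So it vanishes at some
$$c_n=c^*-(\Xi/\Lambda)n^{-1/2}+O(n^{-1}).$$
At $c_n+xn^{-3/2}$ it equals $\Lambda x+o(1)$. At $c^*$ it equals $(\Xi+o(1))n$, which tends to $+\infty$. Put $p_n^*=c_n/\sqrt n$. The statements about cuts follow from (6) and Lemma 11. ∎

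**Proof of Corollary 3.** Let $c\to c_0\in(0,\infty)\setminus\{c^*\}$, and put $\bar m=Np+c(1-p)F_n'(c)/F_n(c)$. If $p'/(1-p')=\lambda e^s$, then
$$\mathbb E_\mu e^{s|G|}=\frac{P_n(p')(1-p')^{-N}}{P_n(p)(1-p)^{-N}}.$$
Take $s=xn^{-3/4}$ and apply Theorem 1. It follows that $(|G|-\bar m)/n^{3/4}$ tends in law to a centred normal variable with variance $c_0\beta'(c_0)$.

To obtain a local limit, let $G'\sim G(n,p)$ be independent of $G$. Given $G\cup G'$, its edges that lie in no triangle of $G\cup G'$ belong to $G$ independently, each with probability $1/(2-p)$.

Couple $G\subseteq G''\sim G(n,p)$, independently of $G'$. The number of edges of $G'$ in no triangle of $G'\cup G''$ has mean $\Theta(n^{3/2})$. By the Efron–Stein inequality, its variance is $O(n^{3/2})$. So, with probability $1-O(n^{-3/2})$, the conditional law of $|G|$ has an independent binomial summand with variance $\Omega(n^{3/2})$. Uniformly in $k$, this gives
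$$\mu(|G|=k)=O(n^{-3/4}),\qquad\mu(|G|=k+1)-\mu(|G|=k)=O(n^{-3/2}).$$

The first bound shows that $\beta'>0$, so $c_0$ and $c$ in the statement exist. The second upgrades the central limit theorem to
$$\mu(|G|=m)\sim\big(2\pi c_0\beta'(c_0)n^{3/2}\big)^{-1/2}\qquad\text{when }\bar m=m.$$
Multiplying by $P_n(p)\,p^{-m}(1-p)^{m-N}$ gives the count. ∎
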